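\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathcal P}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\loctitle}[1]{\bigskip\noindent\textbf{#1}\medskip}

\title[Hedgehogs, critical points and decomposable Julia sets]{Irrationally indifferent fixed points of polynomials have hedgehogs that reach a critical point}
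\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every polynomial of degree $d\geq 2$, every irrationally indifferent fixed point lies in a full continuum that is mapped homeomorphically onto itself and has a critical point on its boundary. This is the existence part of the Mother Hedgehog Conjecture. We apply this to answer a question of Mayer and Rogers: the Julia set of a polynomial is never an indecomposable continuum.
\end{abstract}

\maketitle

\tableofcontents

\section{Definitions and main result}

\subsection{Statement}

A \emph{continuum} is a non-empty compact connected set. A compact subset of $\C$ is \emph{full} if its complement is connected. The \emph{hull} $\hat X$ of a compact set $X$ is the union of $X$ and of the bounded components of $\C- X$.

Let $P$ be a polynomial of degree $d\geq 2$. We denote by $J$ its Julia set, by $K$ its filled Julia set and by $\crit P$ its set of critical points. Assume that
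\[P(0)=0,\qquad P'(0)=\rho=e^{2\pi i\theta},\qquad \theta\text{ irrational}.\]
A \emph{hedgehog} is a full continuum $H\ni 0$, not reduced to a point, such that $P:H\to H$ is a homeomorphism. We call it \emph{regular} if $P$ is injective on a neighborhood of $H$.

P\'erez-Marco \cite{PM} proved that regular hedgehogs exist whether or not the fixed point is linearizable. Childers \cite{Ch} asked whether they accumulate on a critical point. Dudko, Luo and Zhang state the following in \cite[\S1.2]{DLZ}.

\begin{conjecture}[Mother Hedgehog]\label{conj:mh}
There is a unique hedgehog whose boundary contains a critical point.
\end{conjecture}

Fix $d\geq2$. Let $\PP[\theta]$ be the set of monic polynomials of degree $d$ that fix $0$ with multiplier $e^{2\pi i\theta}$. If $\theta$ has bounded type, every $P\in\PP[\theta]$ has a Siegel disk $\Delta(P)$ centered at $0$. The \emph{Zakeri locus} $\ZZ[\theta]\subset\PP[\theta]$ consists of the polynomials all of whose critical points lie on $\partial\Delta(P)$. We say that $\theta$ has a \emph{golden tail} if all but finitely many entries of its continued fraction equal $1$.

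We will use the following theorem. It is due to Dudko and Lyubich \cite{DL} for $d=2$, and to Dudko, Luo and Zhang \cite[\S1.4, Theorem~A]{DLZ} for $d\geq3$.

\begin{theorem}[\cite{DL,DLZ}]\label{thm:dlz}
There exists $\kappa=\kappa(d)$ such that the following holds.
\begin{enumerate}[(a)]
\item If $\theta$ has a golden tail and $P\in\ZZ[\theta]$, then $\ov{\Delta(P)}$ is contained in a closed $\kappa$-quasidisk on which $P$ is injective.
\item Let $\theta_n$ have golden tails and tend to an irrational number. Assume that $P_n\in\ZZ[\theta_n]$ tends to $P$ and that $\ov{\Delta(P_n)}$ has a Hausdorff limit. Then $P$ is injective on this limit.
\end{enumerate}
\end{theorem}

The limit in (b) is the Mother Hedgehog of $P$. This gives Conjecture~\ref{conj:mh} in degree $2$ and on the closure of the Zakeri loci. Those are the cases in which it is proved in \cite{DL,DLZ}.

Buff, Ch\'eritat and Roesch \cite{BCR} showed that the conformal radius of $\Delta(P)$ attains its maximum over $\PP[\theta]$ on $\ZZ[\theta]$. Their theorem bounds the size of all Siegel disks, but says nothing about their shape. We apply their method to a function that measures the failure of injectivity, and obtain the following result.

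\begin{maintheorem}
Let $P$ be a polynomial of degree $d\geq2$ with an irrationally indifferent fixed point at $0$. Then $P$ has a hedgehog $H$ whose boundary lies in $J$ and contains a critical point. This critical point lies in the closure of an increasing union of regular hedgehogs.
\end{maintheorem}

There is no assumption on $\theta$, on the other critical orbits or on the connectivity of $J$. In particular Cremer points are covered, and the answer to the question of Childers is yes. Periodic points are handled by passing to an iterate. We do not prove the uniqueness part of Conjecture~\ref{conj:mh}. Note also that the proof relies on the preprints \cite{BCR,DL,DLZ}, through Theorems~\ref{thm:dlz} and~\ref{thm:bcr}.

\subsection{Application}

A continuum is \emph{decomposable} if it is the union of two proper subcontinua, and \emph{indecomposable} otherwise. Mayer and Rogers \cite{MR} asked whether the Julia set of a polynomial can be an indecomposable continuum. Equivalent conditions are given in \cite{MR,CMR}: for instance, every prime end impression would be the whole Julia set. The difficulty comes from Siegel and Cremer points, see also \cite{BO}. To our knowledge the question was open.

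\begin{corollary}\label{cor:main}
If the Julia set of a polynomial of degree $\geq2$ is connected, then it is decomposable.
\end{corollary}

Call a compact set $M\subset K$ \emph{thin} if $M\cap J$ is nowhere dense in $J$. We use two statements, both proved in Section~\ref{sec:aux}. Both assume that $J$ is connected.

\begin{lemma}\label{lem:cut}
If two distinct external rays land on a thin continuum, then $J$ is decomposable.
\end{lemma}

\begin{proposition}\label{prop:chain}
Let $H$ be given by the main theorem. There is a thin continuum $M\supset H$ on which an external ray lands.
\end{proposition}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Recall that an external ray lands at each repelling periodic point \cite[\S18]{Mi}.

Assume first that all periodic points in $\C$ are repelling. There are $d$ fixed points and $d-1$ fixed rays. So some fixed point receives a ray that is not fixed, hence at least two rays. Lemma~\ref{lem:cut} applies to this point.

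Assume next that there is an attracting or parabolic cycle in $\C$. A component $V$ of its immediate basin is a Jordan domain, by Roesch and Yin \cite{RY}. The first return map is a covering of $\partial V$ of degree at least $2$. Hence $\partial V$ contains infinitely many periodic points, and all but finitely many are repelling. Join two repelling ones by an arc through $V$ and apply Lemma~\ref{lem:cut} to this arc.

In the remaining case there is an irrationally indifferent cycle. Passing to an iterate, we may assume that it is a fixed point, at $0$. Let $M$ be given by Proposition~\ref{prop:chain}, and let $z\in M$ be the landing point of a ray. Let $N_\eps$ be the $\eps$-neighborhood of $M$, and $N'_\eps$ the component of $P^{-1}(N_\eps)$ that contains $H$. The proper map $P:N'_\eps\to N_\eps$ has a critical point, so its degree is at least $2$. Hence the continuum $M'=\bigcap_\eps\ov{N'_\eps}$ contains at least two preimages of $z$, counted with multiplicity, and two distinct rays land on $M'$. It is thin because $M'\subset P^{-1}(M)$. Lemma~\ref{lem:cut} applies.
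\end{proof}

\subsection{Credits}

The induction in Proposition~\ref{prop:max} is the one of \cite{BCR}, with the conformal radius replaced by a more general function. All the a priori bounds come from \cite{DL,DLZ}. The function used in Step~1 below is modeled on the peak functions of the theory of uniform algebras. Taking Hausdorff limits of Siegel disks, and attaching a circle map to a regular hedgehog, are ideas of P\'erez-Marco \cite{PM}. Lemma~\ref{lem:cut} is close to the criteria of \cite{MR,CMR}. The proof of Proposition~\ref{prop:chain} combines a count of univalent inverse branches, as in \cite{Ly}, with a standard count of words avoiding few factors, see \cite{Miller}.

\section{Proof of the main theorem}

\subsection{Preliminary results}

In this subsection, Siegel disks have rotation numbers of bounded type. Let $\phi_P:\D\to\Delta(P)$ be the conformal map with $\phi_P(0)=0$ and $\phi_P'(0)>0$. For $0\leq s<1$ we set
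\[\Delta_s(P)=\phi_P\big(\{|\zeta|\leq s\}\big).\]
These closed disks are invariant. Consider the polynomial in two variables
\[F_P(x,y)=\frac{P(x)-P(y)}{\rho\,(x-y)}.\]
Since $P$ is univalent on $\Delta(P)$, the function $F_P$ does not vanish on $\Delta(P)\times\Delta(P)$. It thus has there a unique holomorphic logarithm $\ell_P$ with $\ell_P(0,0)=0$. Both functions are symmetric in $x$ and $y$.

\begin{lemma}[Size of the Siegel disk]\label{lem:size}
Let $P\in\PP[\theta]$ and $B=d(1+2d^2)^{d-1}$. Then $\Delta(P)\subset D(0,2d^2)$, and $|F_P|\leq B$ on $\Delta(P)\times\Delta(P)$. Moreover, $\diam\Delta(P)\to0$ as $P\to\infty$ in $\PP[\theta]$.
\end{lemma}

\begin{proof}
Write $P(z)=\rho z\prod_{i=1}^{d-1}(1-z/z_i)$ and $r=\min|z_i|$. Since $P$ is monic, $\prod|z_i|=1$. So $r\leq1$, and $r\to0$ as $P\to\infty$.

Let $T=\sup_{\Delta(P)}|z|$ and $0<t<T$. Choose $s$ such that the maximum of $|z|$ on $\Delta_s(P)$ equals $t$, and a point $z$ where it is reached. By invariance $|P(z)|\leq|z|$, whence
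\[\prod_i\Big|1-\frac{t}{|z_i|}\Big|\leq\prod_i\Big|1-\frac z{z_i}\Big|\leq1.\]
The real polynomial $\prod(1-t/|z_i|)$ is therefore bounded by $1$ on $[0,T]$. Markov's inequality for its derivative at $0$ gives $1/r\leq 2(d-1)^2/T$. So $\Delta(P)\subset D(0,2d^2r)$.

On this disk $|z/z_i|\leq2d^2$ for all $i$, so $|P'|\leq B$. Finally, $\rho F_P(x,y)$ is the average of $P'$ on the segment $[x,y]$.
\end{proof}

The next lemma is the only place where Theorem~\ref{thm:dlz} is used. It bounds the argument of $F_P$ as well as its modulus, and we will need both.

\begin{lemma}[The logarithm on the Zakeri locus]\label{lem:zak}
Let $\theta$ be irrational and $\eps>0$. There exist $L>0$ and a neighborhood $N$ of $\theta$ with the following property. If $\theta'\in N$ has a golden tail, $P\in\ZZ[\theta']$ and $x,y\in\Delta(P)$, then
\[|x-y|\geq\eps\implies|\ell_P(x,y)|\leq L.\]
\end{lemma}

\begin{proof}
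Otherwise there are $\theta_n\to\theta$ with golden tails, $P_n\in\ZZ[\theta_n]$ and $x_n,y_n\in\Delta(P_n)$ such that $|x_n-y_n|\geq\eps$ and $\ell_{P_n}(x_n,y_n)\to\infty$. By Lemma~\ref{lem:size} the critical points of $P_n$ are bounded, hence so are its coefficients. After extraction, $P_n\to P$, $x_n\to x$, $y_n\to y$, and $\ov{\Delta(P_n)}$ converges. Theorem~\ref{thm:dlz}(b) gives
\[F_P(x,y)\neq0\quad\text{and}\quad F_P(0,y)\neq0.\]
(If $y=0$ the second value is $1$.)

Let $Z_n$ be the interior of the quasidisk of Theorem~\ref{thm:dlz}(a). Factor
\[F_{P_n}(z,y_n)=\rho_n^{-1}\prod_{i=1}^{d-1}(z-w_{n,i}),\qquad \rho_n=P_n'(0).\]
The roots $w_{n,i}$ are bounded. They lie outside $Z_n$, because $P_n$ is univalent on $Z_n$. The product is bounded below at $z=0$ and at $z=x_n$. So there is $b>0$ such that, for $n$ large, all the $w_{n,i}$ are at distance at least $b$ from $0$ and from $x_n$.

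Quasidisks are uniform domains \cite{GH}. This means that there is $A=A(\kappa)$ and a path $\gamma\subset Z_n$ from $0$ to $x_n$, of length at most $A|x_n|$, with the following property: a point $z\in\gamma$ at arclength $\sigma$ from the nearer end satisfies $\dist(z,\partial Z_n)\geq\sigma/A$. For such a point,
\[|z-w_{n,i}|\geq\max(\sigma/A,\;b-\sigma)\geq b/(1+A).\]
Since $Z_n$ is simply connected and contains $\Delta(P_n)$,
\[\ell_{P_n}(x_n,y_n)-\ell_{P_n}(0,y_n)=\sum_i\int_\gamma\frac{dz}{z-w_{n,i}},\]
and this is bounded. The same argument, with $(y_n,0)$ in place of $(x_n,y_n)$, bounds $\ell_{P_n}(y_n,0)-\ell_{P_n}(0,0)$, which equals $\ell_{P_n}(0,y_n)$. So $\ell_{P_n}(x_n,y_n)$ is bounded, a contradiction.
\end{proof}

We now fix $\theta$ of bounded type. Let $\Lambda\subset\C^{d-1}$ be the set of tuples $(c_1,\dots,c_{d-1})$ that list the critical points of an element of $\PP[\theta]$. It is an affine variety of dimension $d-2$, and its projection to $\PP[\theta]$ is proper. By a \emph{family} we mean a non-constant holomorphic map from a connected Riemann surface $X$ to $\Lambda$. A family is \emph{stable} at $t\in X$ if $\partial\Delta$ undergoes a holomorphic motion over a neighborhood of $t$. A marked critical point is \emph{active} at $t$ if its iterates, as functions of the parameter, are not normal near $t$.

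\begin{theorem}[\cite{BCR}]\label{thm:bcr}
Let $\theta$ have bounded type.
\begin{enumerate}[(a)]
\item For all $P\in\PP[\theta]$, $\Delta(P)$ is a Jordan domain with a critical point on its boundary. The extension of $\phi_P$ to $\ov\D$ depends continuously on $P$.
\item Near a stable parameter, the motion of $\partial\Delta$ extends to a holomorphic motion of $\Delta$ by conformal isomorphisms that conjugate the dynamics.
\item If a given $c_n$ lies on $\partial\Delta$ throughout a family, then the family is everywhere stable. In an everywhere stable family, the set of $n$ such that $c_n\in\partial\Delta$ is constant.
\item At an unstable parameter, every critical point on $\partial\Delta$ is active.
\item Let $2\leq k\leq d-1$. Assume that throughout a family, $c_{k+1},\dots,c_{d-1}$ are periodic and relations $P^{m_n}(c_n)=c_1$ hold for $2\leq n\leq k-1$. Let $X_0$ be a component of the open set where $c_k\notin\partial\Delta$. Then the parameters for which $c_k$ is eventually mapped to $c_1$ are dense in $\partial X_0$.
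\end{enumerate}
\end{theorem}

In \cite{BCR} these are, in order: Theorem~2 (due to Shishikura) and Lemma~10; Theorem~12; Lemmas~14 and~15; Lemma~21; Lemma~19.

\begin{proposition}[Maximum principle]\label{prop:max}
Let $\Phi:\PP[\theta]\to[0,+\infty)$ be continuous and tend to $0$ at infinity. Assume that in every family, $\Phi$ is subharmonic near the stable parameters. Then
\[\sup_{\PP[\theta]}\Phi=\sup_{\ZZ[\theta]}\Phi.\]
\end{proposition}

\begin{proof}
For $d=2$ the two sets coincide. Let $d\geq3$ and $0<a<\sup\Phi$. Call a parameter \emph{high} if $\Phi>a$ there. This is an open condition, and we must find a high parameter in the Zakeri locus.

Suppose that a high point of $\Lambda$ satisfies at most $d-3$ given polynomial equations. It then lies on an irreducible algebraic curve on which these equations hold. Normalizing the curve gives a family over a compact Riemann surface $X$ with at least one puncture, and $\Phi$ tends to $0$ at the punctures. We claim:
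\begin{itemize}
\item[$(*)$] if $X_0\subset X$ is a connected open set of stable parameters and contains a high parameter, then $\partial X_0$ contains a high parameter.
\end{itemize}
Indeed, $\Phi$ reaches its maximum on the closure of $X_0$ in $X$. If it does so at a point of $X_0$, it is constant on $X_0$. Then $X_0$ is relatively compact in $X$, so it has a boundary point, where $\Phi$ takes the same value.

We first show that for $0\leq q\leq d-2$ there is a high parameter at which $q$ marked critical points are periodic. This is clear for $q=0$. Assume it for some $q\leq d-3$, and take a family as above on which the $q$ periodicity equations hold. It contains an unstable high parameter: either the given one, or one provided by $(*)$. At that parameter some critical point lies on $\partial\Delta$. It is not among the $q$ periodic ones, and it is active by (d). By the usual application of Montel's theorem, it is periodic for some arbitrarily close parameters of the family.

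We next show that for $1\leq k\leq d-1$ there is a high parameter such that, after reindexing:
\begin{itemize}
\item $c_1,\dots,c_k$ lie on $\partial\Delta$, and each of $c_2,\dots,c_k$ is eventually mapped to $c_1$;
\item $c_{k+1},\dots,c_{d-1}$ are periodic.
\end{itemize}
For $k=1$ this follows from the case $q=d-2$ and from (a). Assume it for $k-1$. Drop the periodicity equation of $c_k$, keep the other $d-3$ equations, and take a family as above. Let $X_0$ be the component of $\{c_k\notin\partial\Delta\}$ that contains the given parameter.

On $X_0$, a critical point lying on $\partial\Delta$ must be one of $c_1,\dots,c_{k-1}$. It is eventually mapped to $c_1$, so $c_1\in\partial\Delta$. By (c), the family is stable on $X_0$ and all of $c_1,\dots,c_{k-1}$ stay on $\partial\Delta$. By continuity they also do on $\partial X_0$, where moreover $c_k\in\partial\Delta$. By $(*)$ and (e), $\partial X_0$ contains a high parameter at which $c_k$ is eventually mapped to $c_1$. This completes the induction, and $k=d-1$ gives the result.
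\end{proof}

\subsection{Proof}

After an affine conjugacy we may assume that $P\in\PP[\theta]$. Choose $\theta_n\to\theta$ with golden tails, and let
\[P_n(z)=P(z)+(e^{2\pi i\theta_n}-\rho)\,z.\]
Then $P_n\in\PP[\theta_n]$. After extraction, $\ov{\Delta(P_n)}$ converges to a compact set $E$. The proof has two steps.

\loctitle{Step 1.}

We would like to bound $|F|$ from below by the maximum principle. This cannot work directly, since $F$ vanishes at $(c,c)$ for each critical point $c$ on the boundary of the Siegel disk. We use instead the function $(x-y)(1-F^\delta)$, with $\delta$ small.

\begin{proposition}\label{prop:inj}
The polynomial $P$ is injective on $E$.
\end{proposition}

\begin{proof}
Let $\eps>0$, and let $L$ and $N$ be given by Lemma~\ref{lem:zak}. Choose $\delta\in(0,1]$ such that $e^{\delta L}-1\leq\eps$. Fix $s<1$ and $\theta'\in N$ with a golden tail. For $R\in\PP[\theta']$ define
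\[\Phi(R)=\max_{x,y\in\Delta_s(R)}\Big|(x-y)\big(1-e^{\delta\ell_R(x,y)}\big)\Big|.\]

This function is continuous by Theorem~\ref{thm:bcr}(a). By Lemma~\ref{lem:size}, $\Phi(R)\leq(1+B)\diam\Delta(R)$, which tends to $0$ at infinity.

Consider a family $R_t$ near a stable parameter $t_0$, and the motion $h_t:\Delta(R_{t_0})\to\Delta(R_t)$ of Theorem~\ref{thm:bcr}(b). Each $h_t$ is conformal and fixes $0$, so it maps $\Delta_s(R_{t_0})$ onto $\Delta_s(R_t)$. The function
\[(t,x,y)\mapsto F_{R_t}\big(h_t(x),h_t(y)\big)\]
is holomorphic, does not vanish, and equals $1$ when $x=y=0$. So $\ell_{R_t}(h_t(x),h_t(y))$ is holomorphic in $t$. Thus $t\mapsto\Phi(R_t)$ is a continuous supremum of moduli of holomorphic functions, hence subharmonic. Proposition~\ref{prop:max} applies.

Let $R\in\ZZ[\theta']$ and $x,y\in\Delta(R)$. If $|x-y|\leq\eps$, the quantity in the definition of $\Phi$ is at most $(1+B)\eps$. Otherwise $|\ell_R(x,y)|\leq L$, and it is at most $4d^2\eps$. Hence $\Phi\leq C\eps$ on $\ZZ[\theta']$, with $C=\max(1+B,4d^2)$. By Proposition~\ref{prop:max}, the same bound holds on all of $\PP[\theta']$.

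Letting $s\to1$, we get for all large $n$ and all $x,y\in\Delta(P_n)$
\[|x-y|\,\big(1-|F_{P_n}(x,y)|^\delta\big)\leq C\eps.\]
In the limit, this inequality holds for $P$ and all $x,y\in E$. If $x\neq y$ and $P(x)=P(y)$, then $F_P(x,y)=0$, so $|x-y|\leq C\eps$. Since $\eps$ is arbitrary and $C$ depends only on $d$, this is impossible.
\end{proof}

\loctitle{Step 2.}

The set $E$ need not be full, and $P$ might fail to be injective on its hull. We therefore build the hedgehog from the inside.

For $j\geq1$ let $r_j=2^{-j}\dist(0,\crit P)$. By Theorem~\ref{thm:bcr}(a), the distance from $\Delta_s(P_n)$ to $\crit P_n$ decreases continuously to $0$ as $s\to1$. For $n$ large, let $D_{n,j}$ be the smallest of these disks for which the distance equals $r_j$. After a diagonal extraction, $D_{n,j}$ converges to a set $Q_j$ for each $j$. The $Q_j$ form an increasing sequence of continua in $E$, and
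\[0\in Q_j,\qquad P(Q_j)=Q_j,\qquad\dist(Q_j,\crit P)=r_j.\]
In particular $Q_j\neq\{0\}$. Set
\[Q=\ov{\bigcup\nolimits_j Q_j},\qquad H=\hat Q.\]
Then $Q$ is a continuum, $P:Q\to Q$ is a bijection, and $Q$ contains a critical point $c$.

\begin{lemma}\label{lem:regular}
The set $\hat Q_j$ is a regular hedgehog. It meets no attracting or parabolic basin.
\end{lemma}

\begin{proof}
The map $P$ is injective on $Q_j$ and has no critical point there, so it is injective on a neighborhood of $Q_j$. Let $\Psi:\C-\ov\D\to\C-\hat Q_j$ be the conformal map with positive derivative at infinity. For $r>1$ close to $1$, the Jordan curve $\Psi(\{|\zeta|=r\})$ lies in that neighborhood. By the argument principle, $P$ is injective on the Jordan domain that it bounds. It follows that $P(\hat Q_j)=\hat Q_j$, which proves the first claim.

Decrease $r$ slightly. The map $g=\Psi^{-1}\circ P\circ\Psi$ is univalent on $\{1<|\zeta|\leq r\}$. It extends by reflection to $\{1/r\leq|\zeta|\leq r\}$, and induces an analytic diffeomorphism of the unit circle.

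Define $\Psi_n$ and $g_n$ in the same way from $D_{n,j}$ and $P_n$. By the kernel theorem, $\Psi_n\to\Psi$. For $n$ large, $P_n$ is injective on the closed domain bounded by $\Psi_n(\{|\zeta|=r\})$, so $g_n$ is defined on the same annulus as $g$. It converges to $g$ on the two boundary circles, hence on the whole annulus. The rotation number of $g_n$ is $\theta_n$, so that of $g$ is $\theta$. By Denjoy's theorem, $g$ is conjugate to a rotation on the unit circle.

Assume that $\hat Q_j$ meets an attracting or parabolic basin. By invariance it meets every component of the immediate basin. One of these components contains a critical point, and that point is not in $\hat Q_j$. So this component contains a point $z\in\partial\hat Q_j$.

Take a point outside $\hat Q_j$ and two points of $\hat Q_j$, all three close to $z$ and not collinear. Follow the segments from the first point towards the other two, until they meet $\hat Q_j$. We get a small crosscut $\gamma$ of $\C-\hat Q_j$ with distinct endpoints. Then $\Psi^{-1}(\gamma)$ has distinct endpoints $a,b$ on the unit circle \cite[Proposition~2.14]{Po}.

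The iterates of $P$ are equicontinuous at $z$. So if $\gamma$ is small enough, all the $P^m(\gamma)$ stay in $\Psi(\{1<|\zeta|<r\})$. Their diameters tend to $0$, since $\gamma$ is relatively compact in the basin. By Beurling's estimate, $\diam\Psi^{-1}(P^m(\gamma))\to0$ as well. Thus $|g^m(a)-g^m(b)|\to0$, which is impossible for a map conjugate to a rotation.
\end{proof}

\begin{lemma}\label{lem:bord}
We have $\partial H=H\cap J\subset Q$.
\end{lemma}

\begin{proof}
By the maximum principle, $P(H)\subset H$. So the interior of $H$ lies in the Fatou set. Since $\partial H\subset Q$, it is enough to prove that a point $z\in Q-J$ is interior to $H$.

Basins are open, so by Lemma~\ref{lem:regular} the set $Q$ meets no attracting or parabolic basin. By Sullivan's theorem and the classification of periodic Fatou components, some iterate $P^m(z)$ lies in a Siegel disk $W$, of period $k$.

The set $Q\cap W$ is closed in $W$ and forward invariant under $P^k$. It is thus a union of invariant circles, possibly with the center, and $P^k$ maps it onto itself. Hence $P^m(z)=P^{km}(w)$ for some $w\in Q\cap W$. Since $P$ is injective on $Q$, we get $z=P^{km-m}(w)$. So $z$ itself lies in a periodic Siegel disk.

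Take an invariant circle of that disk which surrounds $z$. It separates $z$ from $c$, so it meets $Q$, so it is contained in $Q$. Therefore $z$ is interior to $\hat Q=H$.
\end{proof}

We can now conclude. A point of $\partial H$ has all its preimages in $J$. By Lemma~\ref{lem:bord}, those that lie in $H$ lie in $Q$, so there is exactly one.

By the same lemma, the components of the interior of $H$ are Fatou components, and each is mapped properly onto another. Let $V$ be one of them. The number of preimages in $H$ of a point of $V$, counted with multiplicity, is then constant on $V$. Choose $w\in\partial V$ that is not a critical value. It has a single preimage in $H$, and this preimage is not critical. Since $H$ is compact, points close to $w$ have at most one preimage in $H$. So the constant is at most $1$, and $P$ is injective on $H$.

The compact set $P(H)$ is homeomorphic to $H$, so it is full, by Alexander duality. It contains $Q$ and is contained in $H$, so it equals $H$. Thus $H$ is a hedgehog. The critical point $c$ cannot be interior to $H$, since $P$ is injective on $H$. It lies in the closure of $\bigcup\hat Q_j$. This proves the main theorem.

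\section{Auxiliary statements}\label{sec:aux}

In this section $J$ is connected. The map $P:J\to J$ is a local homeomorphism outside a finite set, and $J$ has no isolated point. It follows from Baire's theorem that images and preimages of thin sets are thin. Likewise, a compact set covered by countably many thin sets is thin.

\subsection{Cutting the Julia set}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
Let $R$ and $R'$ be the rays and $M$ the thin continuum. The rays cut $\C-K$ into two open sectors $S_1$ and $S_2$. Let $J_i=\ov{S_i}\cap K$. This set is the decreasing intersection of the closures of the parts of $S_i$ below an equipotential. So it is a continuum, and $J=J_1\cup J_2$.

The closed set $R\cup M\cup R'$ separates $S_1$ from $S_2$. Otherwise there would be a closed curve that avoids $M\cup R'$ and crosses $R$ exactly once. Its winding number around the landing point of $R$ would be $\pm1$. This is impossible, as that point lies in the unbounded connected set $M\cup R'$. It follows that $J_1\cap J_2\subset M$.

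For $n$ large, $P^n(S_i)=\C-K$, hence $P^n(J_i)=J$. So neither $J_1$ nor $J_2$ is thin, and neither is contained in $M$. If one of them were equal to $J$, the other would be contained in $M$. So both are proper subcontinua.
\end{proof}

\subsection{A convergent chain of preimages}

We now prove Proposition~\ref{prop:chain}. The idea is to attach preimages of $H$ to one another, so as to form a chain that converges exponentially fast. The other critical orbits may be dense in $J$, so the chain has to be chosen with some care. We will use the following result.

\begin{theorem}[Przytycki, \cite{Pr}]\label{thm:prz}
Let $P$ be a polynomial with connected Julia set. Let $\mu$ be an ergodic invariant probability measure on $J$ with $\int\log|P'|\,d\mu>0$. Then $\mu$-almost every point is the landing point of an external ray.
\end{theorem}

The set $H$ is thin. Otherwise $J\subset P^n(H)=H$ for some $n$, whereas $P$ is not injective on $J$. The critical points in $H$ lie in $J$, so they are not periodic. Fix one of them, $c$. For $i\geq0$, let $c_{-i}$ be the point of $H$ such that $P^i(c_{-i})=c$. These points are distinct. By the \emph{postcritical set} we mean the union of the orbits of the critical values, without taking the closure.

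\begin{lemma}\label{lem:piece}
Let $H'$ be the closure of $P^{-1}(H)-H$.
\begin{enumerate}[(a)]
\item $H\cap H'=H\cap\crit P$.
\item The component $Y'$ of $H'$ that contains $c$ is full, and $P(Y')=H$.
\item For $j$ large, $P^{-j}(H')$ is disjoint from the postcritical set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in H$. Points of $H$ close to $P(z)$ have their preimage in $H$ close to $z$. If $z$ is not critical, they have no other preimage close to $z$, so $z\notin H'$. If $z$ is critical, those different from $P(z)$ have another preimage close to $z$, and it is not in $H$. Then $z\in H'$, and $P:H'\to H$ is open at $z$. This proves (a).

The map $P:H'\to H$ is also open at the points of $H'-H$. So every non-empty open and closed subset of $H'$ is mapped onto $H$. The component $Y'$ is a decreasing intersection of such sets, hence $P(Y')=H$.

Assume that $\C-Y'$ has a bounded component $V$. Since $P^{-1}(H)$ is full, $V\subset H\cup H'$. The set $V-\crit P$ is connected, so by (a) it lies in $H$ or in $H'$. In the first case $\partial V\subset H\cap H'$ is finite, which is absurd. In the second case $V\subset Y'$, which is absurd too. This proves (b).

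After an orbit visits $H'$, it stays in $H$. It can then visit $H'$ only at critical points, and at most once at each. So every critical orbit visits $H'$ finitely many times, which gives (c).
\end{proof}

Fix $j$ as in (c). Let $y=c_{-j}$, and let $Y$ be the component of $P^{-j}(Y')$ that contains $y$. It is a thin full continuum, disjoint from the postcritical set, and $P^{j+1}(Y)=H$. Hence $P^{-n}(Y)$ is a disjoint union of $d^n$ continua, each mapped homeomorphically onto $Y$. We call them the \emph{lifts of order $n$}.

Choose distinct integers $i_1,i_2\geq j$ such that $c_{-i_1}$ and $c_{-i_2}$ are not critical values. For $a\in\{1,2\}$, choose $y_a\in Y$ with $P^{j+1}(y_a)=c_{-i_a}$, and set $m_a=i_a+1$. Then
\[P^{m_a}(y_a)=y.\]
Let $m=\max(m_1,m_2)$.

The \emph{order} $m(w)$ of a finite word $w$ in the letters $1,2$ is the sum of the $m_a$ over its letters. We define lifts $Y_w$ of order $m(w)$ by induction, and denote by $G_w:Y\to Y_w$ the inverse of $P^{m(w)}$. For the empty word we take $Y$. Then $Y_{wa}$ is the lift of order $m(wa)$ that contains $G_w(y_a)$. Thus $Y_{wa}$ meets $Y_w$, and an induction on $w$ shows that
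\begin{equation}\label{eq:shift}
P^{m_a}\circ G_{aw}=G_w.
\end{equation}

\begin{lemma}\label{lem:distinct}
Distinct words of the same order give distinct lifts.
\end{lemma}

\begin{proof}
Assume that $ua$ and $u'a'$ have the same order and give the same lift. The point of this lift that is mapped to $y$ is $x=G_u(y_a)=G_{u'}(y_{a'})$.

The point $P^j(y_a)$ lies in $H'$ and is not critical, since its image is not a critical value. So it is not in $H$, while its image is. Hence the orbit of $x$ first enters $H$ at time $m(u)+j+1$. The same holds with $u'$, so $m(u)=m(u')$ and $a=a'$. The lifts $Y_u$ and $Y_{u'}$ then have the same order and both contain $x$, so they coincide. We conclude by induction on the order.
\end{proof}

For an infinite sequence $s$ of letters, let $s|k$ denote its prefix of length $k$.

\begin{lemma}\label{lem:count}
There are $C>0$, $\tau<1$ and a non-empty closed shift-invariant set $\Sigma\subset\{1,2\}^{\mathbb N}$ such that
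\[\diam Y_{s|k}\leq C\tau^k\qquad\text{for all }s\in\Sigma\text{ and }k\geq0.\]
\end{lemma}

\begin{proof}
Let $D$ be an open disk that contains $K$ and satisfies $P^{-1}(D)\subset D$. Let $k_0$ be a large integer, to be chosen below in terms of $d$, $m$ and $D$ only. Take a Jordan domain $U$, with $Y\subset U\subset D$, that contains no critical value of $P^{k_0m}$.

Let $U_w$ be the component of $P^{-m(w)}(U)$ that contains $Y_w$. Call $w$ \emph{simple} if $P^{m(w)}$ is univalent on $U_w$. Words of length at most $k_0$ are simple. By Lemma~\ref{lem:distinct}, distinct simple words of the same order have disjoint sets $U_w$. Words of length $k$ have at most $k+1$ different orders. So a point of $D$ belongs to $U_w$ for at most $k+1$ simple words of length $k$.

We declare two kinds of words of length $k>k_0$ to be \emph{forbidden}.
\begin{itemize}
\item The words $aw$ that are not simple although $w$ is. By \eqref{eq:shift}, $U_w$ then contains a critical value of $P^{m_a}$. So there are at most $2dmk$ such words.
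\item The simple words $w$ with $\area U_w>(4/5)^k$. There are at most $(k+1)(5/4)^k\area D$ of them.
\end{itemize}
Let $\beta_k$ be the number of forbidden words of length $k$. By these bounds, we can choose $k_0$ so that
\[\sum_{k>k_0}\beta_k\,(2/3)^{k-1}\leq\frac12.\]

Let $N_k$ be the number of words of length $k$ with no forbidden factor. We prove by induction that $N_{k+1}\geq\frac32N_k$. Append a letter to such a word of length $k$. If the result has a forbidden factor, it ends with a forbidden word of some length $l$, preceded by a word of length $k+1-l$ with no forbidden factor. The induction hypothesis gives $N_{k+1-l}\leq(2/3)^{l-1}N_k$. Hence
\[N_{k+1}\geq2N_k-\sum_{l\leq k+1}\beta_lN_{k+1-l}\geq\frac32N_k.\]
By compactness, the set $\Sigma$ of infinite sequences with no forbidden factor is non-empty. It is closed and shift-invariant.

Let $w=s|k$ with $s\in\Sigma$ and $k>k_0$. This word is simple, for otherwise its shortest non-simple suffix would be forbidden. So $G_w$ extends to a conformal map $U\to U_w$, and $\area U_w\leq(4/5)^k$. The mean value inequality for $|G_w'|^2$ gives $\diam Y_w\leq C\sqrt{\area U_w}$, where $C$ depends only on $Y$ and $U$. Take $\tau=\sqrt{4/5}$, and increase $C$ to cover the words of length at most $k_0$.
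\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Let $s\in\Sigma$. Consecutive sets $Y_{s|k}$ meet, and each of them meets $J$. By Lemma~\ref{lem:count} they converge to a point $z(s)\in J$, and
\begin{equation}\label{eq:tail}
Y_{s|k}\subset D\big(z(s),C'\tau^k\big)
\end{equation}
for some constant $C'$. The set
\[M(s)=H\cup\{z(s)\}\cup\bigcup_{k\geq0}Y_{s|k}\]
is a thin continuum. It is enough to find $s$ such that a ray lands at $z(s)$.

The map $s\mapsto z(s)$ is continuous. By \eqref{eq:shift}, $P^{m_a}(z(as))=z(s)$ whenever $as\in\Sigma$. So
\[\Gamma=\bigcup_{0\leq n<m}P^n(z(\Sigma))\]
is a forward invariant compact subset of $J$, and each of its points has an iterate in $z(\Sigma)$. Let $\mu$ be an ergodic invariant probability measure on $\Gamma$. By Theorem~\ref{thm:prz}, it remains to prove that $\int\log|P'|\,d\mu>0$.

Assume the contrary, and choose $\eps>0$ with $e^{\eps m}\tau<1$. Let $L_\delta(x)$ be the maximum of $|P'|$ on the closed disk of center $x$ and radius $\delta$. By monotone convergence, $\int\log L_\delta\,d\mu<\eps$ for $\delta$ small. By Birkhoff's theorem, there are $x\in\Gamma$ and $A\geq1$ such that
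\[\prod_{i<n}L_\delta(P^i(x))\leq Ae^{\eps n}\qquad\text{for all }n.\]
Replacing $x$ by an iterate and increasing $A$, we may assume that $x=z(s)$ with $s\in\Sigma$. An induction on the number of iterates then shows that
\[|P^n(x')-P^n(x)|\leq Ae^{\eps n}|x'-x|\]
whenever the right-hand side is at most $\delta$.

Apply this with $n=m(s|k)\leq mk$ and $x'\in Y_{s|k}$. Since $P^n(Y_{s|k})=Y$, the inclusion \eqref{eq:tail} gives, for $k$ large,
\[\diam Y\leq2AC'(e^{\eps m}\tau)^k.\]
The right-hand side tends to $0$, whereas $Y$ is not a point. This contradiction ends the proof.
\end{proof}

\section{Open questions}

Let $H$ be the hedgehog constructed above.
\begin{enumerate}
\item Can $H$ be strictly contained in another hedgehog? This has to be ruled out for the uniqueness part of Conjecture~\ref{conj:mh}.
\item Is $\partial H$ the $\omega$-limit set of each critical point that it contains?
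\item Is the inverse of $P:H\to H$ H\"older continuous? Step~1 gives no explicit modulus of continuity, because Lemma~\ref{lem:zak} is proved by compactness.
\end{enumerate}

For rational maps, the natural counterpart of the Zakeri locus consists of the maps with all $2d-2$ critical points on the boundary of a Siegel disk. We do not know an analogue of Theorem~\ref{thm:dlz} there.
\begin{enumerate}[resume]
\item Do the main theorem and Corollary~\ref{cor:main} extend to rational maps?
\end{enumerate}

\end{document}
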